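\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathrm E\,}
\newcommand{\ee}{\mathrm e}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title{Sharp Inverse Expander Mixing for Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the optimal converse to the expander mixing lemma for $k$-uniform hypergraphs. It lowers the exponent of the logarithm in the theorem of Cohen, Mubayi, Ralli and Tetali from $k-1$ to $k/2$, and replaces the number of vertices by a degree parameter. We show that regular hypergraphs, including Steiner systems, attain the bound at every possible order of discrepancy. The construction also proves a conjecture of Linial and Luria on high-dimensional permutations.
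\end{abstract}

\section{Introduction}

One of the main lessons of the theory of quasirandom graphs \cite{T,CGW} is that the spectrum of a graph and the distribution of its edges control each other. For an $r$-regular graph $G$ on $n$ vertices, let $\lambda(G)$ be the largest absolute value of a nontrivial eigenvalue. Let $\rho(G)$ be the least number such that $\bigl|e(S,T)-\frac rn|S||T|\bigr|\le\rho(G)\sqrt{|S||T|}$ for all disjoint vertex sets $S,T$. The Expander Mixing Lemma \cite{AC} says that $\rho(G)\le\lambda(G)$, and it has the following converse.

\begin{theorem}[Inverse Mixing Lemma for graphs, Bilu and Linial \cite{BL}]\label{thm:BL}
If $G$ is $r$-regular and $\rho=\rho(G)$, then $\lambda(G)=O(\rho\log(2+r/\rho))$.
\end{theorem}

Bilu and Linial also showed that the logarithm is needed. Related inequalities for matrices are due to Bollob\'as and Nikiforov \cite{BN}, Nikiforov \cite{N} and Lev \cite{Lev}.

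Friedman and Wigderson \cite{FW} defined a second eigenvalue for $k$-uniform hypergraphs and proved a mixing lemma for it. Cohen, Mubayi, Ralli and Tetali \cite{CMRT} adjusted the definition on the diagonal and obtained a converse, stated below as Theorem~\ref{thm:CMRT}. For $k\ge3$ their bound always loses a factor of order at least $\log^{k-1}n$. More recently, H\`an \cite{Han} related discrepancy to the spectral gap through a regularity lemma for tensors, while Lucca and Pesenti \cite{LP} and Zhou and Zhu \cite{ZZ} removed logarithmic factors from eigenvalue bounds for random hypergraphs and tensors.

Our first main result, Theorem~\ref{thm:upper}, is that the second eigenvalue $\lambda$ and the discrepancy $\rho$ of any $k$-uniform hypergraph satisfy
\begin{equation}\label{eq:intro}
\lambda=O\bigl(\rho\log^{k/2}(2+\Lambda/\rho)\bigr).
\end{equation}
Here $\Lambda$ is essentially the geometric mean of the maximum degrees of $\lfloor k/2\rfloor$-sets and of $\lceil k/2\rceil$-sets. The second, Theorem~\ref{thm:sharp}, is that \eqref{eq:intro} is best possible, even if every $(k-1)$-set lies in exactly $r$ edges. In fact, for $1\le r\le c_kn$ we determine up to constant factors all pairs $(\rho,\lambda)$ that such hypergraphs can have.

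Most of the work goes into the second result, since at the bottom of the range it requires Steiner systems with $\rho=O(1)$. Linial and Luria \cite[Conjecture 1.1]{LL} conjectured that Latin squares, and permutations of every higher dimension, can have discrepancy this small. They constructed Latin squares with no large empty box, and Kwan and Sudakov \cite{KS} bounded the discrepancy of a random Latin square with logarithmic losses and an additive error. We show that a nearly uniform fractional design can be rounded to a design with error $O(\sqrt r)$ in the spectral norm (Theorem~\ref{thm:round}). This gives our examples, and it gives the conjecture in all dimensions (Corollary~\ref{cor:LL}). The proof relies on absorber theorems of Glock, K\"uhn, Lo and Osthus \cite{GKLO} and of Delcourt and Postle \cite{DP}, from their proofs of Keevash's theorem \cite{K} on the existence of designs.

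\section{General Hypergraph Setting}

\subsection{Notation for eigenvalues and degrees}

Throughout, $k\ge2$ is fixed, implied constants may depend on $k$, and $V$ is a set of $n$ vertices. We identify a set with its indicator function and a number with a constant function. A function $W:\binom Vk\to\R$ defines the symmetric $k$-linear form
\[
W(x^1,\dots,x^k)=\sum_{v_1,\dots,v_k\text{ distinct}}W(\{v_1,\dots,v_k\})\,x^1_{v_1}\cdots x^k_{v_k}.
\]
The \emph{spectral norm} $\norm W$ of a form is the maximum of $|W(x^1,\dots,x^k)|$ over Euclidean unit vectors. For a symmetric form it is attained with $x^1=\dots=x^k$; see \cite{FW}. Put
\[
\rho(W)=\max\frac{|W(V_1,\dots,V_k)|}{\sqrt{|V_1|\cdots|V_k|}},
\]
where $V_1,\dots,V_k$ range over pairwise disjoint nonempty subsets of $V$.

\begin{definition}[\cite{CMRT}]
For a $k$-uniform hypergraph $H\subseteq\binom Vk$ and $\alpha\ge0$, the \emph{second eigenvalue} and the \emph{discrepancy} at density $\alpha$ are $\lambda_{2,\alpha}(H)=\norm{H-\alpha}$ and $\rho_\alpha(H)=\rho(H-\alpha)$.
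\end{definition}

\begin{definition}
Let $\Delta_j$ be the largest number of edges of $H$ that contain a given $j$-set, and put
\[
D_j=\Delta_j+\alpha\binom{n-j}{k-j},\qquad \Lambda=\sqrt{D_{\lfloor k/2\rfloor}D_{\lceil k/2\rceil}}.
\]
\end{definition}

If $\alpha$ is the edge density, then $D_j\le2\Delta_j$. If the maximum codegree $\Delta_{k-1}$ is $r$, then $D_j\le(r+\alpha n)n^{k-1-j}$ for $j<k$, so $\Lambda\le(r+\alpha n)n^{(k-2)/2}$.

\subsection{Hypergraph Inverse Mixing Lemmas}

The mixing lemma is the inequality $\rho_\alpha(H)\le\lambda_{2,\alpha}(H)$. The known converse reads as follows.

\begin{theorem}[Cohen, Mubayi, Ralli and Tetali \cite{CMRT}]\label{thm:CMRT}
A $k$-uniform hypergraph $H$ of maximum codegree $r$ and discrepancy $\rho=\rho_\alpha(H)$ satisfies
$\lambda_{2,\alpha}(H)=O\bigl(\rho\,(1+\log^{k-1}((r+\alpha n)n^{k-2}/\rho))\bigr)$.
\end{theorem}

We improve both the exponent and the argument of the logarithm.

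\begin{theorem}[Sharp Inverse Mixing Lemma]\label{thm:upper}
Let $H$ be a $k$-uniform hypergraph, let $\alpha\ge0$, and suppose that $\rho=\rho_\alpha(H)>0$. Then
\[
\lambda_{2,\alpha}(H)=O\bigl(\rho\log^{k/2}(2+\Lambda/\rho)\bigr).
\]
In particular, if $H$ has maximum codegree $r$, then
\[
\lambda_{2,\alpha}(H)=O\bigl(\rho\log^{k/2}(2+(r+\alpha n)n^{(k-2)/2}/\rho)\bigr).
\]
\end{theorem}

\begin{remark}
For $k=2$ this recovers Theorem~\ref{thm:BL}. For every $k$, when $\alpha$ is the edge density, the first bound depends only on $\rho$ and on the degrees, and not on $n$.
\end{remark}

The proof in \cite{CMRT} groups the coordinates of a vector by their size. We group them by their rank. Order the coordinates of $x$ by decreasing absolute value, breaking ties by a fixed order. For $j\ge0$, let $I_j$ be the set of coordinates whose rank is in $[2^j,2^{j+1})$, and let $a_j=2^{j/2}\max_{v\in I_j}|x_v|$, with $a_j=0$ if $I_j$ is empty. We call the $I_j$ the \emph{classes} of $x$ and the $a_j$ its \emph{coefficients}.

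\begin{lemma}\label{lem:classes}
The coefficients of $x$ satisfy $\sum_ja_j^2\le2\norm x^2$.
\end{lemma}

\begin{proof}
The coordinates with rank in $(2^{j-1},2^j]$ contribute at least $a_j^2/2$ to $\norm x^2$.
\end{proof}

\begin{lemma}\label{lem:flat}
Let $W=H-\alpha$. Suppose that $\norm{u^i}_\infty\le1$ and that $u^i$ has at most $s_i$ nonzero coordinates, where $1\le s_1\le\dots\le s_k$. Then
\[
|W(u^1,\dots,u^k)|\le\min\bigl\{(2k)^k\rho,\ k!\,\Lambda\sqrt{s_1/s_k}\bigr\}\sqrt{s_1\cdots s_k}.
\]
\end{lemma}

\begin{proof}
Assign each vertex independently and uniformly to one of the parts $P_1,\dots,P_k$. Then $W(u^1,\dots,u^k)=k^k\,\E W(u^1|_{P_1},\dots,u^k|_{P_k})$, as in \cite{CMRT}. For a fixed partition, multilinearity lets us assume that the nonzero entries are $\pm1$. Splitting by sign gives $2^k$ terms, each at most $\rho\sqrt{s_1\cdots s_k}$ in absolute value. This is the first bound.

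Fixing the first $j$ indices shows that $|W(u^1,\dots,u^k)|\le k!\,D_js_1\cdots s_j$. Take the geometric mean of this for $j=\lfloor k/2\rfloor$ and for $k-j$. Since $s_1\cdots s_j\le(s_1/s_k)\,s_{k-j+1}\cdots s_k$, the second bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $x^1,\dots,x^k$ be unit vectors with coefficient sequences $a^1,\dots,a^k$. For $\mathbf j=(j_1,\dots,j_k)$ put $\ell(\mathbf j)=\max j_i-\min j_i$. Split each vector into its classes and apply Lemma~\ref{lem:flat}, using the symmetry of $W$. This gives
\begin{equation}\label{eq:split}
|W(x^1,\dots,x^k)|\le O(1)\sum_{\mathbf j}\min\{\rho,\ \Lambda2^{-\ell(\mathbf j)/2}\}\,a^1_{j_1}\cdots a^k_{j_k}.
\end{equation}
Let $\ell\ge1$ be an integer. If $\ell(\mathbf j)\le\ell$, then all the $j_i$ lie in one of the intervals $Q_m=[m\ell,(m+2)\ell)$, and no integer lies in more than two of these intervals. Hence
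\[
\sum_{\ell(\mathbf j)\le\ell}a^1_{j_1}\cdots a^k_{j_k}
\le(2\ell)^{k/2}\sum_m\prod_{i=1}^k\norm{a^i|_{Q_m}}
\le2(2\ell)^{k/2}\prod_{i=1}^k\norm{a^i}=O(\ell^{k/2}).
\]
The first step is Cauchy--Schwarz inside $Q_m$, and the second is Cauchy--Schwarz over $m$ applied to the factors $i=1,2$. With $L=\lceil2\log_2(2+\Lambda/\rho)\rceil$, the right side of \eqref{eq:split} is therefore
\[
O\Bigl(\rho L^{k/2}+\Lambda\sum_{\ell>L}2^{-\ell/2}\ell^{k/2}\Bigr)=O(\rho L^{k/2}).\qedhere
\]
\end{proof}

\section{Regular Hypergraph Setting}

\subsection{Notation for designs}

From now on $k\ge3$ and $n$ is large. Sets of $k$, $k-1$ and $k-2$ vertices are called \emph{blocks}, \emph{faces} and \emph{ridges}. A function $W$ on blocks is \emph{$r$-regular} if $\sum_{S\supset e}W(S)=r$ for every face $e$. Thus a $1$-regular hypergraph is a Steiner system. We fix
\[
\alpha=\frac r{n-k+1},\qquad\Lambda_0=rn^{(k-2)/2},
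\]
so that an $r$-regular hypergraph has density $\alpha$ and $\Lambda=\Theta(\Lambda_0)$.

For a set $X$ of faces, $\Delta(X)$ is the largest number of its members containing a given ridge. Write $\partial S$ for the set of faces of a block $S$. A \emph{decomposition} of $X$ is a family of blocks $S$ for which the sets $\partial S$ partition $X$. A multiset of faces is \emph{divisible} if, for $0\le i\le k-2$, the number of its members containing any given $i$-set is a multiple of $k-i$. Each $\partial S$ is divisible, and integer combinations preserve divisibility. The pair $(n,r)$ is \emph{admissible} if $r$ copies of $\binom V{k-1}$ form a divisible multiset. This is necessary for an $r$-regular hypergraph to exist, and it always holds when $k!\mid r$.

\begin{definition}
An \emph{octahedron} is an injection $T:[k]\times\{0,1\}\to V$. Its blocks are the sets $T_\omega=\{T(i,\omega_i):i\in[k]\}$ for $\omega\in\{0,1\}^k$. The block $T_\omega$ is \emph{even} or \emph{odd} according to $|\omega|=\sum_i\omega_i$. The faces of $T$ are the $h=k2^{k-1}$ faces of its blocks.
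\end{definition}

The even blocks decompose the set of faces of $T$, and so do the odd blocks. Exchanging one class for the other therefore preserves regularity.

\subsection{Sharpness of the Inverse Mixing Lemma}

An $r$-regular hypergraph has $\rho_\alpha\ge(1-\alpha)\sqrt r$, as one sees by taking $k-1$ singletons and the $r$ vertices that complete them to an edge. It has $\rho_\alpha=O(\Lambda_0)$ by Lemma~\ref{lem:flat}. The next theorem says that these bounds, the mixing lemma and Theorem~\ref{thm:upper} are the only constraints.

\begin{theorem}[Sharpness]\label{thm:sharp}
There is $c=c(k)>0$ such that the following holds for all admissible $(n,r)$ with $n$ large and $1\le r\le cn$. If
\[
\sqrt r\le s\le\Lambda_0\qquad\text{and}\qquad s\le t\le s\log^{k/2}(2+\Lambda_0/s),
\]
then some $r$-regular $k$-uniform hypergraph $H$ on $n$ vertices has $\rho_\alpha(H)=\Theta(s)$ and $\lambda_{2,\alpha}(H)=\Theta(t)$.
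\end{theorem}

\begin{remark}
We do not construct exactly regular examples for $cn<r\le n/2$. This does not affect the sharpness of Theorem~\ref{thm:upper}, since such an $r$ can be replaced by a smaller admissible value of the same order.
\end{remark}

We deduce Theorem~\ref{thm:sharp} from the following result.

\begin{theorem}[Spectral rounding]\label{thm:round}
There is $c=c(k)>0$ such that the following holds for all admissible $(n,r)$ with $n$ large and $1\le r\le cn$. If $P:\binom Vk\to[(1-c)\alpha,(1+c)\alpha]$ is $r$-regular, then some $r$-regular hypergraph $H$ satisfies $\norm{H-P}=O(\sqrt r)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}, assuming Theorem~\ref{thm:round}]
We plant a tensor power of the vector $(i^{-1/2})$, which is also behind the matrix examples in \cite{BN,N}. Put $m=\lfloor\frac12(ns/r)^{2/k}\rfloor$. Then $\Omega(n^{1/k})\le m\le n/2$ and $\alpha m^{k/2}=\Theta(s)$. For an integer $m'\in[m,n/2]$, take disjoint pairs of vertices $\{v_i^+,v_i^-\}$, $i\le m'$. Let $u(v_i^\pm)=\pm\min\{1,\sqrt{m/i}\}$, and let $u=0$ elsewhere. Define $Z(S)=\prod_{v\in S}u(v)$ if the block $S$ contains none of the pairs, and $Z(S)=0$ otherwise. Then $|Z|\le1$, and $Z$ is $0$-regular because the two members of each pair cancel.

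The $i$th largest entry of $|u|$ is at most $\sqrt{2m/i}$, so $\sum_{v\in V'}|u(v)|\le\sqrt{8m|V'|}$ for every $V'\subseteq V$. Hence $\rho(Z)\le(8m)^{k/2}$. Disjoint subsets of $\{v_1^+,\dots,v_m^+\}$ show that $\rho(Z)\ge\lfloor m/k\rfloor^{k/2}$. Also $\norm Z\le\norm u^k$ and $Z(u,\dots,u)\ge(\norm u^2-2k)^k$, so $\norm Z=\Theta(\norm u^k)$.

As $m'$ increases, $\norm u^2/(2m)=1+\sum_{m<i\le m'}1/i$ grows in steps of at most $1$, from $1$ to a value of order $\log(2+n/m)=\Theta(\log(2+\Lambda_0/s))$. We can therefore choose $m'$ with $\alpha\norm Z=\Theta(t)$. Apply Theorem~\ref{thm:round} to $P=\alpha(1+cZ)$. The resulting $H$ has
\[
\rho_\alpha(H)=\Theta(s)\pm O(\sqrt r),\qquad\lambda_{2,\alpha}(H)=\Theta(t)\pm O(\sqrt r).
\]
Both quantities are also at least $(1-\alpha)\sqrt r$, and $t\ge s\ge\sqrt r$. So they are $\Theta(s)$ and $\Theta(t)$.
\end{proof}

To prove Theorem~\ref{thm:round} we build a random design that consists mostly of octahedra. Completing it by absorption creates a bias that we cannot prescribe, and whose norm may be far larger than $\sqrt r$. We show that this bias is pointwise small up to a Poisson-like error. A minimax argument then cancels it by choosing between the even and the odd blocks of each octahedron.

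\subsection{Lemmas on Poisson Noise}

We take one copy of each face in each of $r$ \emph{colors}. A colored octahedron uses the copies of its faces in its own color. We work with three finite sets $\Sigma$, each with a reference weight $\mu$:
\begin{itemize}
\item the colored faces, with $\mu=1$;
\item the (uncolored) blocks, with $\mu=\alpha$;
\item the colored octahedra, with $\mu=\beta$, where $1/\beta=\Theta(n^{k+1})$ is the number of octahedra having a given face.
\end{itemize}
By double counting, the colored octahedra having a given block have total weight $2\alpha$. We write \emph{whp} for ``with probability $1-o(1)$ as $n\to\infty$''. All estimates are uniform in $r$.

\begin{definition}
For $K\ge1$, let $\xi_K:\Sigma\to\mathbb Z$ be the difference of two independent Poisson processes with intensity $K\mu$ at each point. A random function $\zeta:\Sigma\to\R$ is a \emph{noise} if, for some $K=O(1)$,
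\[
\E\Phi(\zeta)\le\E\Phi(K\xi_K)\qquad\text{for every convex }\Phi:\R^\Sigma\to\R.
\]
We write $\nu\preceq\nu'$ if there is a noise $\zeta$ such that whp $\nu\le\nu'+\zeta$ at all points of $\Sigma$.
\end{definition}

By Jensen's inequality, $\E\Phi(K\xi_K)$ increases with $K$. Convexity and the symmetry of $\xi_K$ show that a linear combination of noises with a common $K$ is a noise, provided that the coefficients are fixed and have total absolute value $O(1)$. No independence is needed for this. In particular, a bounded number of relations $\preceq$ may be added or chained.

Part (b) of the next lemma is a convex comparison between a martingale and a Poisson process. See \cite{ABP,Er} for other comparisons of this kind.

\begin{lemma}\label{lem:noise}
\begin{enumerate}
\item[(a)] Let $Q$ be a fixed nonnegative $\Sigma\times\Sigma'$ matrix with row sums $O(1)$ and $\mu Q=O(\mu')$. If $\zeta$ is a noise on $\Sigma$, then $\zeta Q$ is a noise on $\Sigma'$. Hence $\nu\preceq\nu'$ implies $\nu Q\preceq\nu'Q$.
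\item[(b)] Let $\nu_1,\dots,\nu_N$ be nonnegative random functions on $\Sigma$, each of total mass $O(1)$, adapted to a filtration $(\mathcal P_i)$. Put $\bar\nu_i=\E[\nu_i\mid\mathcal P_{i-1}]$. If the \emph{compensator} $\sum_i\bar\nu_i$ is always $O(\mu)$ at every point, then $\sum_i(\nu_i-\bar\nu_i)$ is a noise.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Scale $Q$ so that its row sums are at most $1$. Move each point of the two Poisson processes independently according to $Q$, deleting it with the remaining probability. This gives two independent Poisson processes of intensity $K\mu Q\le K'\mu'$, where $K'=O(1)$. Add independent points to raise both intensities to $K'\mu'$. In this coupling $\xi_KQ$ is a conditional expectation of $\xi_{K'}$, and Jensen's inequality applies.

(b) Scale so that each mass is at most $1$ and $\sum_i\bar\nu_i\le K\mu$. Make each $\nu_i$ a probability measure by putting the missing mass on a dummy point. Using fresh randomness, let $\Pi_i$ consist of a Poisson$(1)$ number of points, the first drawn from $\nu_i$ and the others independently from $\bar\nu_i$. Given $\mathcal P_{i-1}$ and $\Pi_1,\dots,\Pi_{i-1}$, the process $\Pi_i$ is Poisson with intensity $\bar\nu_i$. Finally let $\Pi_{N+1}$ be Poisson on $\Sigma$ with intensity $\bar\nu_{N+1}=K\mu-\sum_{i\le N}\bar\nu_i$.

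For $f\ge0$ vanishing at the dummy point, successive conditioning gives
\[
\E\prod_{i\le N+1}\exp\bigl(-\ip{\Pi_i}f+\ip{\bar\nu_i}{1-\ee^{-f}}\bigr)=1.
\]
The intensities add up to $K\mu$ on $\Sigma$. So the restriction $\Pi$ of $\sum_i\Pi_i$ to $\Sigma$ has the Laplace transform of a Poisson process of intensity $K\mu$, and is such a process. On the other hand,
\[
\E[\Pi-K\mu\mid\mathcal P_N]=(1-\ee^{-1})\sum_{i\le N}(\nu_i-\bar\nu_i).
\]
Since $\Pi-K\mu$ is itself a conditional expectation of $\xi_K$, Jensen's inequality finishes the proof.
\end{proof}

We record one instance of (a). For a set $U$ of colored faces, let $\widehat U(S)$ be $1/n$ times the number of members of $U$ contained in the block $S$. Then, for a constant $\eta$,
\begin{equation}\label{eq:hat}
\widehat U\le k\alpha,\qquad\text{and}\qquad U\preceq\eta\ \Longrightarrow\ \widehat U\preceq k\eta\alpha.
\end{equation}

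\begin{lemma}\label{lem:test}
Let $\zeta$ be a noise with constant $K$.
\begin{enumerate}
\item[(a)] For $\mathcal S\subseteq\Sigma$ and $\theta>0$, we have $\E\exp(\theta\ip\zeta{\mathcal S}/K)\le\exp\bigl(2K\mu|\mathcal S|(\cosh\theta-1)\bigr)$.
\item[(b)] Let $\mathcal G$ be a fixed family of $\ee^{O(n)}$ functions on $\Sigma$ with $\norm g_\infty=O(1)$ and $\mu\sum g^2=O(n)$. Then
\[
\E\sup_{g\in\operatorname{conv}\mathcal G}\bigl(|\ip\zeta g|+|\ip\zeta{|g|}|\bigr)=O(n).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Both expressions are convex in $\zeta$, so we may take $\zeta=K\xi_K$. Then (a) is an equality. For (b), note that $\xi_K$ is a Poisson process of intensity $2K\mu$ whose points carry independent uniform signs. Condition on the points. The contraction principle \cite[Theorem 4.12]{LT} bounds the expected supremum of $|\ip{\xi_K}{|g|}|$ by twice that of $|\ip{\xi_K}g|$. The latter supremum is attained on $\mathcal G$, where $\E\ee^{\pm\ip{\xi_K}g}=\exp(2K\mu\sum(\cosh g-1))=\ee^{O(n)}$. Its expectation is therefore at most $\log(2|\mathcal G|)+O(n)$.
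\end{proof}

\subsection{Designs Built from Octahedra}

The aim of this subsection is the following statement.

\begin{proposition}\label{prop:flex}
For every $\ep>0$ there is $c>0$ such that, for admissible $(n,r)$ with $r\le cn$, there are a random set $M$ of colored octahedra and a random set $R$ of blocks with
\[
(1-\ep)\beta\preceq M\preceq(1+\ep)\beta,\qquad R\preceq\ep\alpha.
\]
Moreover, whp the blocks in $R$ and the blocks of the members of $M$ are all distinct, and $R$ together with the even blocks of $M$ is $r$-regular.
\end{proposition}

We use two known results.

\begin{theorem}[Absorbers, Glock, K\"uhn, Lo and Osthus \cite{GKLO}]\label{thm:abs}
For every divisible $(k-1)$-uniform hypergraph $G$ there is a $(k-1)$-uniform hypergraph $B$ on a superset of $V(G)$, with no edge inside $V(G)$, such that $B$ and $B\cup G$ both have decompositions.
\end{theorem}

\begin{theorem}[Refined omni-absorbers, Delcourt and Postle \cite{DP}]\label{thm:omni}
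There is $C_0=C_0(k)$ such that, for large $n$ and every $X\subseteq\binom V{k-1}$ with $\Delta(X)\le n/C_0$, there are $A\subseteq\binom V{k-1}\setminus X$ and $\mathcal F\subseteq\binom Vk$ with the following properties.
\begin{enumerate}
\item[(i)] $\Delta(A)\le C_0\max\{\Delta(X),\,n^{1-1/(k-1)}\log n\}$.
\item[(ii)] Each $F\in\mathcal F$ has $\partial F\subseteq X\cup A$ and $|\partial F\cap X|\le1$, and each face lies in at most $C_0$ members of $\mathcal F$.
\item[(iii)] For every divisible $L\subseteq X$, some subfamily of $\mathcal F$ decomposes $L\cup A$.
\end{enumerate}
\end{theorem}

Our construction follows the outline of \cite{DP}: reserve some faces, build an absorber, regularize, pack, and cover what is left. The new point is to control each step in the order $\preceq$.

Choose $p$ small in terms of $k$ and $\ep$, put $\delta=p^{2k}$, and choose $c$ small in terms of $p$. The letter $C$ denotes constants that depend only on $k$, whereas $O(\cdot)$ may also depend on $p$. If a step fails, we halt and take all later objects to be empty.

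Let $q$ be the least positive integer with $(n,q)$ admissible. Then $q\mid r$ and $q\le k!$. Split the colors into \emph{bundles} of size $q$, and call one color in each bundle its \emph{leader}. A subscript $j$ denotes the part of a colored set that has color $j$.

\begin{lemma}\label{lem:absorber}
There are random sets $X\subseteq U$ of faces in the leading colors, and a random set $\mathcal B$ of blocks, such that $U\preceq Cp$, $\mathcal B\preceq Cp\alpha$, and whp the following hold.
\begin{enumerate}
\item[(a)] $\Delta(U_j)\le Cpn$ for all $j$, and each face lies in at most $Cr$ blocks of $\mathcal B$.
\item[(b)] For each leader $j$, each face lies in at least $p^{k-1}n/2$ blocks whose other faces are in $X_j$.
\item[(c)] $\mathcal B$ is a disjoint union of sets $\mathcal B_j$ such that, for each leader $j$ and each divisible $L\subseteq X_j$, some subfamily of $\mathcal B_j$ decomposes $L\cup(U_j\setminus X_j)$.
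\end{enumerate}
\end{lemma}

\begin{proof}
Put each face of each leading color into $X$ independently with probability $p$. Then $X\preceq p$ by Lemma~\ref{lem:noise}(b). By Chernoff's inequality, whp (b) holds and $\Delta(X_j)\le2pn$ for all $j$. Let $A_j,\mathcal F_j$ be given by Theorem~\ref{thm:omni}. We know little about where their members lie, so we use them only as a plan for a random absorber. The device of replacing a face by an equivalent gadget comes from \cite{GKLO,DP}, and random gadgets are attached to an omni-absorber in \cite{DKP}.

\emph{The plan.} For $e\in A_j$ take new vertices $v_e$ and $v_{e,x}$ ($x\in e$) outside $V$. Put $e_x=e-x+v_e$ and $G_e=\{e_x-y+v_{e,x}:x\in e,\ y\in e_x\}$. As functions on faces,
\[
G_e=\{e\}-\partial(e+v_e)+\sum_{x\in e}\partial(e_x+v_{e,x}).
\]
For $e\in X_j$ put $G_e=\{e\}$. It follows that $G_F=\bigcup_{e\in\partial F}G_e$ is divisible for each $F\in\mathcal F_j$. Give it an absorber $B_F$ as in Theorem~\ref{thm:abs}, on new vertices of its own, and fix decompositions of $B_F$ and of $B_F\cup G_F$. We call $B_F\cup G_F$ a \emph{gadget}. There are boundedly many isomorphism types of $G_F$, so we may assume that each gadget has at most $C$ vertices.

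The \emph{planned faces} of color $j$ are the members of the pairwise disjoint sets $G_e$ and $B_F$. The \emph{planned blocks} are those of the fixed decompositions. Each new vertex lies in at most $C$ gadgets, and each planned face lies in at most $C$ planned blocks of its color. Every planned block contains a new vertex, since a gadget has at most one face inside $V$. If $\mathcal Q\subseteq\mathcal F_j$ decomposes $L\cup A_j$, then decomposing $B_F\cup G_F$ for $F\in\mathcal Q$ and $B_F$ for $F\notin\mathcal Q$ covers exactly $L$ and the planned faces outside $X_j$.

\emph{The embedding.} We map the new vertices of all colors into $V$ one at a time, keeping $V$ fixed. Call two vertices \emph{close} if, for some new vertex $z$, both lie in gadgets containing $z$. The image of the next vertex is chosen uniformly subject to three rules:
\begin{itemize}
\item close vertices have distinct images;
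\item planned faces of the same color have distinct images;
\item planned blocks, of whatever colors, have distinct images.
\end{itemize}
The \emph{load} of a ridge $\sigma\subset V$ in color $j$ is the number of pairs $(f,g)$ in which $f$ is a planned face of color $j$ and $g\subset f$ is a ridge already mapped onto $\sigma$. We halt if a load exceeds $C_1pn$, where $C_1=C_1(k)$ is large.

Until then, the three rules exclude at most $C$, $CC_1pn$ and $Cr$ images respectively. Here the first rule separates sets that are completed at the same step. For the third we use that a face of $V$ is the image of at most one planned face of each color. So each image is chosen with conditional probability at most $2/n$.

Fix $j$ and $\sigma$, and consider the pairs $(f,g)$ with $g\cap V\subseteq\sigma$. By (i) and (ii), at most $Cpn^{i+1}$ of them have exactly $i$ new vertices in $g$. Give such a pair the weight $i!(2/n)^i$, so that the total weight is at most $Cpn$. The pairs can be split into at most $C$ classes, in each of which no two of the ridges $g$ share a new vertex. Within a class, the probability that $t$ given pairs all count towards the load is at most the product of their weights. So the class contributes $t$ or more with probability at most $(Cpn)^t/t!$. If $C_1$ is large, a union bound shows that whp we never halt.

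Let $U$ and $\mathcal B$ be the images of the planned faces and blocks. Then (a) and (c) hold whp. Now apply Lemma~\ref{lem:noise}(b) to the sets completed at each step. The compensator of $U\setminus X$ at a colored face is at most $2/n$ times the total load of its ridges, and so is at most $Cp$. Thus $U\preceq Cp$. The compensator of $\mathcal B$ is at most $C\widehat U$, because a block is completed by adding one random vertex to a face already in $U$. By \eqref{eq:hat}, $\mathcal B\preceq Cp\alpha$.
\end{proof}

The next lemma is the boosting argument of \cite{GKLO}.

\begin{lemma}\label{lem:boost}
Given $U$, there is a function $w$ on colored octahedra, with $0\le w\le(1+Cp)\beta$ and $(1-Cp)\beta\preceq w$, whose sum over the octahedra having a given colored face is $0$ if that face is in $U$ and $1$ otherwise.
\end{lemma}

\begin{proof}
Fix a color $j$, and call a vertex set \emph{free} if it contains no member of $U_j$. By Lemma~\ref{lem:absorber}(a), all but a $Cp$ fraction of the $2k$-sets, and of the $(3k-1)$-sets, that contain a given free face are free. Give each free $2k$-set the weight $w_0=\binom{n-k+1}{k+1}^{-1}$. The total weight on a free face $e$ is then $1-\eta_e$, where $0\le\eta_e\le Cp$.

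The inclusion matrix between the faces and the $2k$-subsets of a $(3k-1)$-set $J$ is invertible \cite{G}. So for $e\subset J$ there are bounded real weights on the $2k$-subsets of $J$ with total $1$ on $e$ and $0$ on every other face. For each free $e$, add $\eta_e$ times the average of these weightings over all free $J\supset e$. Every free face now has total $1$. A given $2k$-set is affected by at most $Cn^{k-1}$ pairs $(e,J)$, each by at most $Cpn^{-2k}$. Hence the weight of a free $2k$-set is $(1\pm Cp)w_0$.

Share the weight of each $2k$-set equally among the octahedra on it. The result is $(1\pm Cp)\beta$ on octahedra with a free vertex set and $0$ on the others. Each free face has total $\beta'/\beta$ if $\beta'$ is the share corresponding to $w_0$; we scale all shares by the same factor so that $\beta'=\beta$, which is the normalization meant in the previous sentence. Call this function $w$. Then
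\[
w(T)\ge(1-Cp)\beta-\beta\,|\{e\in U_j:e\subset V(T)\}|.
\]
The subtracted function is $\preceq Cp\beta$ by Lemma~\ref{lem:noise}(a).
\end{proof}

\begin{lemma}\label{lem:greedy}
There is a random set $M$ of colored octahedra with $w-4\delta\beta\preceq M\preceq w+\delta\beta$ such that no two members share a colored face or a block, and no member has a colored face in $U$ or a block in $\mathcal B$.
\end{lemma}

\begin{proof}
Condition on the outcome of Lemma~\ref{lem:absorber}. Our constants will not depend on this outcome, so the noises we find are also noises unconditionally. Let $N=\sum w=\Theta(rn^{k-1})$, put $y(t)=1/(1+(h-1)t)$, and define $\tau$ by $y(\tau)^{1/(h-1)}=\delta$. Draw $\lfloor\tau N\rfloor$ colored octahedra independently from $w/N$. \emph{Accept} each one whose colored faces are not covered by those accepted earlier, and let $M_0$ be the accepted set.

We first track degrees by the usual method (compare \cite{BB}). For a colored face $e\notin U$, let $d_i(e)\le1$ be the $w$-weight of the octahedra having $e$ as a face whose other faces are uncovered after $i$ draws. The octahedra having two given faces have total weight $O(1/n)$. Hence a given set of at most $h$ uncovered faces $e'\notin U$ is met by an octahedron accepted at the next draw with probability
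\begin{equation}\label{eq:hit}
\frac1N\Bigl(\sum_{e'}d_i(e')+O(1/n)\Bigr).
\end{equation}
Write $y_i=y(i/N)$ and $E_i=\max_e|d_i(e)-y_i|$. By \eqref{eq:hit}, the increment $d_{i+1}(e)-d_i(e)$ has conditional mean $-((h-1)y_i^2+O(E_i+1/n))/N$. It is nonpositive and of size $O(1/n)$, so its conditional variance is $O(1/(nN))$. By Freedman's inequality \cite{F} and a union bound, whp the martingale parts of all the $d_i(e)$ stay below $n^{-1/3}$ in absolute value. As $d_0=1$ and $y'=-(h-1)y^2$, we then have $E_i\le O(n^{-1/3})+O(1/N)\sum_{l<i}E_l$. Thus $E_i=O(n^{-1/3})$ throughout.

Let $w_i$ be $w$ restricted to the octahedra with no covered face after $i$ draws, and let
\[
z_i=\prod_{l<i}(1-hy_l/N)=y_i^{h/(h-1)}+o(1).
\]
By \eqref{eq:hit}, whp the conditional mean of $w_{i+1}/z_{i+1}-w_i/z_i$ is $o(\beta/N)$ at every point and every step. The functions $(w_i-w_{i+1})/z_{i+1}$ are nonnegative, have mass $O(1)$, and always have conditional mean $O(\beta/N)$. Lemma~\ref{lem:noise}(b) therefore gives noises $\zeta_i$, with a common constant, such that whp $w_i/z_i=w+o(\beta)+\zeta_i$ for all $i$.

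The compensator of $M_0$ is $\frac1N\sum_iw_i\le\tau w$, and $\frac1N\sum_iz_i\to\int_0^\tau y(t)^{h/(h-1)}\,dt=1-\delta$. So whp $M_0$ equals $(1-\delta)w+o(\beta)$ plus a noise. Since $w\le\frac32\beta$, we get $w-3\delta\beta\preceq M_0\preceq w+\delta\beta$.

Finally, discard each accepted octahedron that shares a block with $\mathcal B$ or with an octahedron accepted earlier. Let $b(S)$ count the appearances of $S$ in $\mathcal B$ and in members of $M_0$. Then $b\preceq5\alpha$ by Lemma~\ref{lem:noise}(a). The compensator of the discarded set at $T$ is at most $2\tau\beta\min\{1,\sum_\omega b(T_\omega)\}$. By both parts of Lemma~\ref{lem:noise}, the discarded set is $\preceq10\cdot2^k\tau\alpha\beta$, which is at most $\delta\beta$ when $c$ is small. Let $M$ be what remains.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flex}]
The bounds on $M$ follow from Lemmas~\ref{lem:boost} and~\ref{lem:greedy}. Let $L$ be the set of colored faces that are neither in $U$ nor covered by $M$. Its indicator at $e$ is the sum of $w-M$ over the octahedra having the face $e$. So $L\preceq4\delta$ by Lemma~\ref{lem:noise}(a). Apply Lemma~\ref{lem:test}(a), with a small constant $\theta$, to the faces of one color through one ridge. A union bound shows that whp $\Delta(L_j)\le5\delta n$ for all $j$.

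We cover the members $e$ of $L$ one at a time. Let $j$ be the leader of the bundle containing the color of $e$. Choose uniformly a block $e+v$ whose other faces are unspent members of $X_j$, and which is not in $\mathcal B$, is not a block of $M$, and has not been chosen before. Declare its other faces \emph{spent}. Halt if some ridge lies in more than $p^{k-1}n/(8k)$ spent faces of one color. Until then, by Lemma~\ref{lem:absorber}, the number of choices is at least
\[
p^{k-1}n/2-p^{k-1}n/8-Cr\ge p^{k-1}n/4.
\]

Fix a bundle and a ridge $\sigma$. A step spends a face through $\sigma$ only if $\sigma\subset e$ or $\sigma\setminus e=\{v\}$. There are at most $C\delta n$ steps with $\sigma\subset e$. There are at most $C\delta n^2$ steps with $|\sigma\setminus e|=1$, and each picks the relevant $v$ with conditional probability at most $4p^{1-k}/n$. By Chernoff's inequality, whp every ridge lies in at most $C\delta p^{1-k}n=Cp^{k+1}n$ spent faces of each color, so we do not halt. The set $\mathcal C$ of chosen blocks has compensator at most $4p^{1-k}\widehat L$. Hence $\mathcal C\preceq p\alpha$ by \eqref{eq:hat}.

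For a leader $j$, the unspent part of $X_j$ is obtained from $q$ copies of $\binom V{k-1}$ by removing the faces of some octahedra, the faces of some blocks of $\mathcal C$, and the decomposable set $U_j\setminus X_j$. It is therefore divisible, and Lemma~\ref{lem:absorber}(c) decomposes it together with $U_j\setminus X_j$. Let $R$ consist of $\mathcal C$ and these decompositions. Every colored face is now covered exactly once, and $R\le\mathcal C+\mathcal B\preceq Cp\alpha\le\ep\alpha$.
\end{proof}

\subsection{Rounding in the Spectral Norm}

For a unit vector $x$, put $x_S=\prod_{v\in S}x_v$. Following Kahn and Szemer\'edi \cite{FKS}, call a block $S$ \emph{heavy} if $|x_S|>\sqrt r/n$, and \emph{light} otherwise. For the heavy blocks we estimate many boxes jointly, as Zhou and Zhu \cite{ZZ} do for tensors with independent entries.

\begin{lemma}\label{lem:heavy}
Let $G\preceq3\alpha$ be a random hypergraph whose codegrees are whp at most $2r$. Then whp every unit vector $x$ satisfies $\sum_{S\in G\text{ heavy}}|x_S|=O(\sqrt r)$.
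\end{lemma}

\begin{proof}
Let $x$ have classes $I_j$ and coefficients $a_j$, and let $\tilde x$ equal $a_j2^{-j/2}$ on $I_j$. Let $Y_i$ and $b_i$ be the classes and coefficients of the vector $(\prod_{v\in e}\tilde x_v)_e$ indexed by faces. By Lemma~\ref{lem:classes}, $\sum a_j^2\le2$ and $\sum b_i^2\le2^k$. For nonempty $Y_i$ and $I_j$, put
\[
\mathcal S_{ij}=\{e+v:\ e\in Y_i,\ e\subseteq I_0\cup\dots\cup I_j,\ v\in I_j\setminus e\},\qquad s=2^j,\qquad t=\sqrt{r2^{i+j}}.
\]
These sets cover all blocks, $|\mathcal S_{ij}|\le t^2/r$, and $|x_S|\le b_ia_j\sqrt r/t$ on $\mathcal S_{ij}$. In particular, heavy blocks occur only when $t\le2^kn$, which we now assume.

We count the possibilities for $\mathcal S_{ij}$ as $x$ varies. There are $\exp(O(s\log(\ee n/s)))$ choices of $I_0,\dots,I_j$. The faces inside their union have at most $(j+1)^{k-1}$ types, according to how many vertices they take from each class. The product of $\tilde x$ is constant on a type, so $Y_i$ meets each type in an interval of the fixed tie-breaking order. This leaves at most $(2s)^{2k(j+1)^{k-1}}=\ee^{O(s)}$ choices.

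Apply Lemma~\ref{lem:test}(a) with $\theta=\frac12\log(2^{k+3}n/t)\ge1$. Take a union bound over these sets and over the $O(\log^2n)$ pairs $(i,j)$, noting that $s\log(\ee n/s)\ge\log n$. Whp, for all $x,i,j$,
\[
|G\cap\mathcal S_{ij}|=O\bigl(t\sqrt{t/n}+s\log(\ee n/s)/\theta\bigr).
\]
If $t\ge s$, then $\log(\ee n/s)\le2\theta+\log(t/s)$, so the last term is $O(\sqrt{st})$. If $t<s$, the codegree bound gives $|G\cap\mathcal S_{ij}|\le2r2^i=2t^2/s$ instead. The heavy sum is therefore at most
\[
O(\sqrt r)\sum_{i,j:\ t\le2^kn}b_ia_j\Bigl(\sqrt{t/n}+\sqrt{\min\{s/t,\ t/s\}}\Bigr).
\]
Since $t=\sqrt r\,2^{(i+j)/2}$ and $t/s=\sqrt r\,2^{(i-j)/2}$, the row and column sums of the matrix in parentheses are bounded by geometric series with sum $O(1)$. So the double sum is $O(\norm a\norm b)=O(1)$.
\end{proof}

For a function $\phi$ on blocks, put $g_\phi(T)=\sum_\omega(-1)^{|\omega|}\phi(T_\omega)$. Let $\psi_\phi(S)$ be the mean of $g_\phi(T)$ over the octahedra with $T_{(0,\dots,0)}=S$. The colored octahedra with $T_{(0,\dots,0)}=S$ have total weight $2^{1-k}\alpha$, so
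\begin{equation}\label{eq:psi}
\alpha\sum|\psi_\phi|\le2^{k-1}\beta\sum|g_\phi|,\qquad
\alpha\sum\psi_\phi^2\le2^{k-1}\beta\sum g_\phi^2\le4^k\alpha\sum\phi^2,
\end{equation}
where $g_\phi$ is summed over colored octahedra.

\begin{lemma}\label{lem:null}
If $Z$ is $0$-regular, then $|\ip Z\phi|\le|\ip Z{\psi_\phi}|$.
\end{lemma}

\begin{proof}
Given $T_{(0,\dots,0)}=S$, a block $T_\omega$ with $|\omega|=i$ is uniform among the $\binom ki\binom{n-k}i$ blocks $S'$ with $|S'\setminus S|=i$. Thus
\[
\psi_\phi(S)=\sum_{i=0}^k(-1)^i\binom{n-k}i^{-1}\sum_{|S'\setminus S|=i}\phi(S').
\]
We have $\sum_{S\supseteq I}Z(S)=0$ whenever $|I|<k$. Inclusion--exclusion gives $\sum_{S:\,S\cap S'=I}Z(S)=(-1)^{k-|I|}Z(S')$ for $I\subseteq S'$. Hence $\ip Z{\psi_\phi}=\ip Z\phi\sum_i\binom ki/\binom{n-k}i$, and the last sum is at least $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Apply Proposition~\ref{prop:flex} with $\ep=2^{-k-3}$, and take $c\le\ep$. For $\eta\in[-1,1]^M$, let $H_\eta$ equal $1$ on $R$, equal $\frac12(1+(-1)^{|\omega|}\eta_T)$ on the block $T_\omega$ of $T\in M$, and equal $0$ elsewhere. Whp every $H_\eta$ is $r$-regular, and it is a hypergraph when $\eta\in\{\pm1\}^M$. By Lemma~\ref{lem:noise}(a), $(1-\ep)\alpha\preceq H_0\preceq(1+2\ep)\alpha$. So Lemma~\ref{lem:heavy} applies to the support of $H_0$, whose indicator is at most $2H_0$. Also, the $0$-regular function $Z=H_0-P$ satisfies
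\begin{equation}\label{eq:Z}
-3\ep\alpha\preceq Z\preceq3\ep\alpha.
\end{equation}

Let $\mathcal N$ be a $1/(2k)$-net of the unit sphere of size $\ee^{O(n)}$. Every $W$ satisfies
\begin{equation}\label{eq:net}
\norm W\le2\,k!\max_{x\in\mathcal N}\Bigl|\sum_SW(S)x_S\Bigr|.
\end{equation}
For $x\in\mathcal N$, let $\phi_x(S)=nx_S/\sqrt r$ if $S$ is light, and $0$ otherwise. Then $\norm{\phi_x}_\infty\le1$ and $\alpha\sum\phi_x^2=O(n)$. Let $\mathcal T=\{\pm\phi_x:x\in\mathcal N\}$ and $\mathcal K=\operatorname{conv}\mathcal T$.

By \eqref{eq:psi}, Lemma~\ref{lem:test}(b) applies to each of the families $\{g_\phi\}$, $\{g_\phi^2\}$ and $\{\psi_\phi\}$, where $\phi\in\mathcal T$. By Markov's inequality, we can fix an outcome in which all the whp statements hold, and in which the suprema in that lemma are $O(n)$ for the noises in \eqref{eq:Z} and in the bounds on $M$. Write $m(\phi)=\beta\sum|g_\phi|$. Since $g_\phi$ and $\psi_\phi$ are linear in $\phi$, every $\phi\in\mathcal K$ satisfies
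\begin{align*}
\sum_{T\in M}|g_\phi(T)|&\ge(1-\ep)m(\phi)-O(n),\\
|\ip Z\phi|\le|\ip Z{\psi_\phi}|&\le3\ep\alpha\sum|\psi_\phi|+O(n)\le\tfrac3{16}m(\phi)+O(n).
\end{align*}
In the second line we used Lemma~\ref{lem:null}, then \eqref{eq:Z} against the nonnegative functions $(|\psi_\phi|\pm\psi_\phi)/2$, and then \eqref{eq:psi}. Now $\ip{H_\eta-P}\phi=\ip Z\phi+\frac12\sum_{T\in M}\eta_Tg_\phi(T)$, so
\[
\max_{\phi\in\mathcal K}\ \min_{\eta\in[-1,1]^M}\ip{H_\eta-P}\phi
=\max_{\phi\in\mathcal K}\Bigl(\ip Z\phi-\frac12\sum_{T\in M}|g_\phi(T)|\Bigr)\le O(n).
\]
By the minimax theorem and the symmetry of $\mathcal K$, a single $\eta$ has $|\ip{H_\eta-P}\phi|=O(n)$ for all $\phi\in\mathcal T$.

Choose independent signs $\eta'_T$ with means $\eta_T$, and let $H=H_{\eta'}$. For $\phi\in\mathcal T$ we have $\sum_{T\in M}g_\phi(T)^2\le(1+\ep)\beta\sum g_\phi^2+O(n)=O(n)$. By Hoeffding's inequality and a union bound over $\mathcal T$, some choice of signs has $|\ip{H-H_\eta}\phi|=O(n)$ for all $\phi\in\mathcal T$.

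For this $H$ and any $x\in\mathcal N$, the light blocks contribute $(\sqrt r/n)\ip{H-P}{\phi_x}=O(\sqrt r)$ to $\sum_S(H-P)(S)x_S$. The heavy blocks of $H$ contribute $O(\sqrt r)$ by Lemma~\ref{lem:heavy}. The heavy part of $P$ contributes at most $2\alpha(n/\sqrt r)\sum_Sx_S^2=O(\sqrt r)$. The theorem follows from \eqref{eq:net}.
\end{proof}

\subsection{Comparison with Random Tensors and the Linial--Luria Conjecture}

Taking $P=\alpha$ in Theorem~\ref{thm:round} shows that the least second eigenvalue of an $r$-regular hypergraph is $\Theta(\sqrt r)$ for all admissible $r\le cn$. A random tensor with independent entries of density $r/n$ has centered norm of this order when $r=\Omega(\log n)$. For $r=1$, however, its centered norm has order $\sqrt{\log n/\log\log n}$ \cite{ZZ}, whereas our Steiner systems have bounded second eigenvalue.

A \emph{$d$-dimensional permutation} of order $n$ is an array $[n]^{d+1}\to\{0,1\}$ with exactly one $1$ on each axis-parallel line. We view it as a $(d+1)$-linear form, and write $J$ for the all-ones form. The second assertion below is Conjecture 1.1 of \cite{LL}.

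\begin{corollary}\label{cor:LL}
There is an absolute constant $C$ such that, for every $d\ge2$ and every large $n\equiv1,3\pmod6$, some $d$-dimensional permutation $A_d$ of order $n$ has $\norm{A_d-J/n}\le C^{d-1}$. In particular, for all $V_1,\dots,V_{d+1}\subseteq[n]$,
\[
\Bigl|A_d(V_1,\dots,V_{d+1})-\frac{|V_1|\cdots|V_{d+1}|}n\Bigr|\le C^{d-1}\sqrt{|V_1|\cdots|V_{d+1}|}.
\]
\end{corollary}

\begin{proof}
Theorem~\ref{thm:round} with $k=3$ and $r=1$ gives a Steiner triple system $H$ with $\norm{H-\alpha}=O(1)$. Define a Latin square by $x*x=x$, and by $x*y=z$ when $\{x,y,z\}\in H$. Let $A_2$ be its array and let $N_2=A_2-J/n$. The form $N_2$ differs from $H-\alpha$ by the diagonal form, which has norm $1$, and by a form whose squared entries sum to $O(1)$. So $\norm{N_2}\le C$.

Let $A_d$ be the indicator of $(\cdots(x_1*x_2)\cdots)*x_d=x_{d+1}$. This is a $d$-dimensional permutation. Put $N_d=A_d-J/n$, and view each $N_d$ as a $d$-linear map into $\R^n$. All line sums of these arrays vanish, so the cross terms drop out when we compose, and
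\[
N_d(u_1,\dots,u_d)=N_2\bigl(N_{d-1}(u_1,\dots,u_{d-1}),u_d\bigr).
\]
Hence $\norm{N_d}\le C^{d-1}$.
\end{proof}

Linial and Luria also expect the discrepancy bound to hold for almost every Latin square. Our construction does not address that question.

\end{document}
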